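\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\acg}{A\rtimes_\alpha G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\C}{\mathbf C}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

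\begin{document}

\title{Primitive ideals induced from pure states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for discrete groups Mackey's little group method, taken up to
weak equivalence, needs no type~I hypothesis. If a countable group $G$ acts
amenably on a separable $C^*$-algebra $A$, then every primitive ideal of $\acg$
is induced from an irreducible representation of $A$ and an irreducible
projective representation of the group fixing its equivalence class. Moreover,
$\Prim(\acg)$ is the quasi-orbit space of an explicit space of such data. The
first statement also holds, for an arbitrary action, for each primitive ideal
with nuclear quotient. It follows that every primitive ideal of a separable
nuclear $C^*$-algebra comes from a pure state that stays pure on any given
regular subalgebra.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

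In this paper we describe the primitive ideal space of a crossed product, with
its topology, in terms of the pure states of the coefficient algebra and the
projective representations of subgroups. Unless we say otherwise, $G$ is a
countable discrete group, $A$ is an arbitrary separable $C^*$-algebra, and
$B=\acg$ is the full crossed product, with canonical unitary multipliers
$\delta_g$.

The standard tool is the theorem of Sauvageot and Gootman--Rosenberg
\cite{Sau77,Sau79,GR}. If $G$ is amenable, it says that every primitive ideal
of $B$ is induced from $A\rtimes_\alpha G_P$, where $G_P$ is the stabilizer of
some $P\in\Prim(A)$. Echterhoff and Williams explain in \cite[\S4]{EW} why this
falls short of a description of $\Prim(B)$. One wants a set of concrete
representations that maps onto $\Prim(B)$, and a topology on that set for which
the map is a quotient map. They obtain such a set when $A$ is type~I. In general
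there are two obstacles. First, the theorems on induction from $G_P$ carry a
homogeneity hypothesis (\cite[Proposition~2.1]{Sau79}, \cite[Theorem~1.7]{EW}).
Second, $A\rtimes_\alpha G_P$ need be no simpler than $B$: when $G$ acts
trivially on $\Prim(A)$, nothing is gained.

We avoid both obstacles by returning to Mackey's stabilizers of irreducible
representations.

\begin{definition}\label{def-data}
Let $\phi$ be a pure state of $A$ with GNS triple
$(\pi_\phi,\cH_\phi,\xi_\phi)$. Its \emph{little group} is
\[
G_\phi:=\{g\in G:\pi_\phi\circ\alpha_g\cong\pi_\phi\}.
\]
For $g\in G_\phi$ choose a unitary $u_\phi(g)$ implementing $\alpha_g$ in
$\pi_\phi$, so that $u_\phi(g)u_\phi(h)=\omega_\phi(g,h)u_\phi(gh)$ for a scalar
cocycle $\omega_\phi$. Let $C_\phi:=C^*(G_\phi,\bar\omega_\phi)$ be the twisted
group algebra, with canonical unitaries $t_g$. For a representation $\tau$ of
$C_\phi$ put
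\[
\Ind(\phi,\tau):=\Ind_{G_\phi}^G\bigl((\pi_\phi\otimes1)\rtimes
(u_\phi\otimes\tau)\bigr).
\]
\end{definition}

If $\tau$ is irreducible, then so is $\Ind(\phi,\tau)$. These representations
exhaust the dual of $B$ when $A$ is type~I and the orbits in $\hat A$ are
locally closed \cite{Mac,Tak}. In general they are far from doing so. We prove
that they nevertheless account for all primitive ideals.

Recall from \cite{AD87} that $\alpha$ is \emph{amenable} if there is a
$G$-equivariant conditional expectation of $\ell^\infty(G,Z(A^{**}))$ onto
$Z(A^{**})$. This holds if $G$ is amenable, and it holds if the reduced crossed
product is nuclear. For amenable actions the full and reduced crossed products
agree.

\begin{thm}\label{thm-set}
Let $J$ be a primitive ideal of $\acg$. Suppose that
\begin{enumerate}
\item the action $\alpha$ is amenable, or
\item the quotient $(\acg)/J$ is nuclear.
\end{enumerate}
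Then $J=\ker\Ind(\phi,\tau)$ for a pure state $\phi$ of $A$ and an irreducible
representation $\tau$ of $C_\phi$.
\end{thm}

\begin{remark}
If $P=\ker\pi_\phi$, then $G_\phi\subset G_P$. Inducing from $G_\phi$ to $G_P$
gives an irreducible representation whose restriction to $A$ is homogeneous with
kernel $P$. So (a) sharpens the discrete case of \cite{GR}. In (b) nothing is
assumed about the group or the action, and that case seems to be new even for
commutative $A$.
\end{remark}

The kernel of $\Ind(\phi,\tau)$ depends only on $\phi$ and $\ker\tau$. Thus we
have a map $\Ind:X\to\Prim(B)$, where
\[
X:=\{(\phi,L):\phi\text{ is a pure state of }A,\ L\in\Prim(C_\phi)\}.
\]
To topologize $X$ we use the completely positive contractions
$E_\phi:B\to C_\phi$ given by
\begin{equation}\label{eq-E}
E_\phi(a\delta_g):=
\begin{cases}
\ip{\pi_\phi(a)u_\phi(g)\xi_\phi}{\xi_\phi}\,t_g&\text{if }g\in G_\phi,\\
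0&\text{otherwise.}
\end{cases}
\end{equation}
We write $\tau_\theta$ for the GNS representation of a state $\theta$ of
$C_\phi$.

\begin{definition}\label{def-top}
A set $\Sigma\subset X$ is \emph{closed} if it has the following property.
Suppose that $(\phi_n,L_n)\in\Sigma$, that $\theta_n$ is a state of $C_{\phi_n}$
vanishing on $L_n$, and that
\begin{equation}\label{eq-conv}
\theta_n\circ E_{\phi_n}\to\theta\circ E_\phi
\end{equation}
pointwise for some pure state $\phi$ and some state $\theta$ of $C_\phi$. Then
$(\phi,L)\in\Sigma$ for every $L\in\Prim(C_\phi)$ containing $\ker\tau_\theta$.
\end{definition}

These sets are stable under intersections and, by passing to subsequences, under
finite unions. Checking \eqref{eq-conv} requires no knowledge of the norm of
$B$. It amounts to $\phi_n\to\phi$ together with one scalar limit for each
$g\in G_\phi$ (Remark~\ref{rem-conv}). Let $\Gamma$ be the group of multipliers
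$a\delta_g$, with $a$ a unitary in the unitization of $A$. It acts on $X$ by
conjugation.

\begin{thm}\label{thm-top}
Suppose that $\alpha$ is amenable. Then $\Ind:X\to\Prim(\acg)$ is a continuous
open surjection, and two points have the same image if and only if their
$\Gamma$-orbits have the same closure. Consequently,
\[
I\mapsto\{(\phi,L)\in X:E_\phi(I)\subset L\}
\]
is an order-reversing bijection from the ideals of $\acg$ onto the closed
$\Gamma$-invariant subsets of $X$.
\end{thm}

The little groups of an amenable action are amenable (Lemma~\ref{lem-amen}). So
the ideal structure of $B$ is reduced to the pure states of $A$ and twisted
group algebras of amenable groups. For example, if $G$ is free, then every
$C_\phi$ is $\C$ or $C(\T)$, whatever $A$ may be.

Because case (b) of Theorem~\ref{thm-set} allows any group, it has a consequence
in which no group appears. A $C^*$-subalgebra $A\subset D$ is \emph{regular} if
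it contains an approximate identity for $D$, and $D$ is generated by the
elements $n$ with $nAn^*\cup n^*An\subset A$. We say that $D$ is \emph{graded}
by $G$ if it is the closed span of closed subspaces $D_g$ with
$D_gD_h\subset D_{gh}$ and $D_g^*=D_{g^{-1}}$.

\begin{thm}\label{thm-reg}
Let $A\subset D$ be separable $C^*$-algebras. Suppose that
\begin{enumerate}
\item $D$ is graded by a countable amenable group and $A=D_e$, or
\item $D$ is nuclear and $A$ is regular in $D$.
\end{enumerate}
Then every primitive ideal of $D$ is the kernel of an irreducible representation
whose restriction to $A$ is a direct sum of irreducible representations. In
particular, it comes from a pure state of $D$ that is pure on $A$.
\end{thm}

This covers twisted and partial crossed products by amenable groups, and
Cuntz--Pimsner algebras over their cores. It also covers nuclear algebras of
\'etale groupoids and of inverse semigroup actions, with no Hausdorff condition
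and no conditional expectation. For groups it gives the following.

\begin{cor}\label{cor-groups}
Let $N$ be an open normal subgroup of a second countable locally compact group
$G$, with $G/N$ amenable. Then every irreducible representation of $G$ is weakly
equivalent to an irreducible representation obtained by Mackey's little group
construction from some $\pi\in\hat N$.
\end{cor}

For commutative $A$, the topology of $\Prim(B)$ was found by Williams for
abelian groups \cite{Wil}. Christensen and Neshveyev found it, in the setting of
amenable \'etale groupoids, for stabilizers of local polynomial growth
\cite{CN2,CN3}. Definition~\ref{def-top} is modelled on their work and on
Baggett's \cite{Bag}, and the sets $E_\phi(I)$ are noncommutative versions of
the isotropy fibers of \cite{CN1}. The groupoid forms of the Effros--Hahn
theorem \cite{Ren,IW} stop, like \cite{GR}, at the algebra of a stabilizer. For
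general $A$, much is known about when $B$ is simple or its ideals are detected
by $A$; see \cite{Kis,OP,AS,Sie,KM,KS}. Those results give conditions that
exclude further ideals. Theorem~\ref{thm-top} lists the ideals when no such
condition holds.

Our proof follows Sauvageot's plan of restricting a representation to isotropy
and inducing it back. The isotropy we use is the part of the action that becomes
inner in the von Neumann algebra generated by $A$. The new step is to separate
that algebra from the projective representation in its commutant before
inducing. This produces a factor representation with the original kernel whose
states decompose into extensions of pure states. Cutting down by small
projections goes back to Connes \cite{Con75} and is basic to \cite{Kis,OP}.
Deducing amenability from injectivity is an idea of Zimmer \cite{Zim} and
Anantharaman-Delaroche \cite{AD79}.

We treat only discrete groups, and Example~\ref{ex-compact} shows that
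Theorem~\ref{thm-set} is false for compact ones. We do not address the induction
conjecture of \cite{EW} itself. For discrete groups, the program that motivated
it can be carried out without it.

\section{Representations induced from little groups}\label{sec-little}

Here we collect the elementary facts about Definition~\ref{def-data}. The map
$E_\phi$ is the composite of restriction to $A\rtimes_\alpha G_\phi$, a
homomorphism into $B(\cH_\phi)\otimes C_\phi$, and a slice map. So it is a
completely positive contraction, and its range is clearly dense. Changing the
$u_\phi(g)$ by scalars changes the $t_g$ by the inverse scalars and does not
affect $E_\phi$.

\begin{lemma}\label{lem-mackey}
Let $\phi$ be a pure state of $A$.
\begin{enumerate}
\item Let $(\rho,U)$ be a covariant representation, and write the
$\pi_\phi$-isotypic subspace of $\rho$ as $\cH_\phi\otimes\cK$. For
$g\in G_\phi$, the operator $U_g$ acts on it as $u_\phi(g)\otimes\tau(t_g)$,
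where $\tau$ is a representation of $C_\phi$. The unit vectors giving the state
$\phi$ on $A$ are those of the form $\xi_\phi\otimes\eta$, and they give the
states $\ip{\tau(E_\phi(\cdot))\eta}{\eta}$ on $B$.
\item The map $\theta\mapsto\theta\circ E_\phi$ is an affine homeomorphism from
the states of $C_\phi$ onto the states of $B$ extending $\phi$. The GNS
representation of $\theta\circ E_\phi$ is $\Ind(\phi,\tau_\theta)$.
\item $\Ind(\phi,\tau)$ annihilates an ideal $I$ if and only if
$\tau(E_\phi(I))=0$. It is irreducible if $\tau$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
The unitary $U_g$ carries the $\pi_\phi$-isotypic subspace onto the
$\pi_\phi\circ\alpha_g^{-1}$-isotypic subspace. The two are orthogonal if
$g\notin G_\phi$. If $g\in G_\phi$, then $(u_\phi(g)^*\otimes1)U_g$ commutes
with $\pi_\phi(A)\otimes1$. A unit vector giving $\phi$ generates a copy of
$\pi_\phi$ in which it corresponds to $\xi_\phi$. This proves (a).

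The space of $\Ind(\phi,\tau)$ is the direct sum, over $G/G_\phi$, of the
translates of $\cH_\phi\otimes\cH_\tau$, and these summands are the isotypic
subspaces for $A$. Hence its commutant is isomorphic to $\tau(C_\phi)'$. Also,
$\xi_\phi\otimes\cH_\tau$ is cyclic, and $\xi_\phi\otimes\eta$ is cyclic if
$\eta$ is cyclic for $\tau$. Now (b) and (c) follow from (a) and the density of
the range of $E_\phi$.
\end{proof}

\begin{remark}\label{rem-conv}
For $g\in G_\phi$ fix $a_g\in A$ with $E_\phi(a_g\delta_g)=t_g$. If
$\phi_n\to\phi$, then every cluster point of $\theta_n\circ E_{\phi_n}$ extends
$\phi$. By Lemma~\ref{lem-mackey}(b), condition \eqref{eq-conv} therefore holds
exactly when $\phi_n\to\phi$ and
$\theta_n(E_{\phi_n}(a_g\delta_g))\to\theta(t_g)$ for all $g\in G_\phi$.
\end{remark}

For $\gamma\in\Gamma$ put $\gamma\phi:=\phi(\gamma^*\cdot\gamma)$. There is a
unique isomorphism $\gamma_*:C_\phi\to C_{\gamma\phi}$ with
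$E_{\gamma\phi}(\gamma b\gamma^*)=\gamma_*(E_\phi(b))$. Indeed, for $\gamma=a$
we may keep $\pi_\phi$ and $u_\phi$ and replace $\xi_\phi$ by
$\pi_\phi(a)\xi_\phi$. For $\gamma=\delta_s$ we may use
$\pi_\phi\circ\alpha_s^{-1}$ and $sgs^{-1}\mapsto u_\phi(g)$. The action on $X$
is $\gamma(\phi,L):=(\gamma\phi,\gamma_*L)$. It is by homeomorphisms, and $\Ind$
is constant on orbits. By Kadison's transitivity theorem, every vector state of
$\pi_\phi$ has the form $a\phi$.

\begin{lemma}\label{lem-amen}
If $\alpha$ is amenable, then any subgroup $H$ fixing the quasi-equivalence
class of a factor representation of $A$ is amenable.
\end{lemma}

\begin{proof}
The central cover $c$ of the representation is a minimal projection of
$Z(A^{**})$ fixed by $H$. If $\Theta$ is the equivariant expectation, then
$\Theta(F)c=m(F)c$ defines an $H$-invariant mean $m$ on $\ell^\infty(G)$. Since
$H$ acts freely on $G$, it is amenable.
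\end{proof}

\section{Exhausting the primitive ideal space}\label{sec-set}

This section contains the proof of Theorem~\ref{thm-set}. We use direct
integrals over separable Hilbert spaces as in \cite[Chapter~IV]{TakI}, and we
discard null sets without comment.

\subsection{Restricting to a Field of Subgroups}

Let $(\rho,U)$ be a covariant representation on a separable Hilbert space. Let
$\cZ\subset\rho(A)'$ be an abelian von Neumann algebra normalized by $U$. A
\emph{field of subgroups} in $\cZ$ is a family of projections $z_g\in\cZ$ such
that
\begin{equation}\label{eq-field}
\begin{gathered}
z_e=1,\qquad z_{g^{-1}}=z_g,\qquad z_gz_h\le z_{gh},\\
U_sz_gU_s^*=z_{sgs^{-1}},\qquad z_gU_g\in\cZ'.
\end{gathered}
\end{equation}
Write $\cZ=L^\infty(Y,\mu)$ with $\mu$ a probability measure. Then
$H_y:=\{g:z_g(y)=1\}$ is a subgroup, and the decomposable operators $\rho(a)$
and $z_gU_g$ define a covariant representation of $(A,H_y)$ in the fibre over
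$y$. Therefore
\begin{equation}\label{eq-Phi}
\Phi(a\delta_g):=\rho(a)z_gU_g
\end{equation}
extends to a completely positive contraction on $B$.

Let $G$ act on $\ell^\infty(G,\cZ)$ by $(sF)(g)=U_sF(s^{-1}g)U_s^*$. The
subalgebra
\[
\cL:=\{F\in\ell^\infty(G,\cZ):z_hF(hg)=z_hF(g)\text{ for all }g,h\}
\]
is invariant and contains the constant functions $\cZ$. It is $L^\infty$ of the
space $\mathcal G$ of pairs $(y,H_yg)$, where $\mathcal G$ carries $\mu$ and
counting measure on the cosets. We call the field \emph{coamenable} if there is
an equivariant conditional expectation $\Theta:\cL\to\cZ$. If $G$ is amenable,
then an invariant mean provides one.

\begin{lemma}\label{lem-reiter}
If the field is coamenable and $I$ is an ideal of $B$ with $\Phi(I)=0$, then
$(\rho\rtimes U)(I)=0$.
\end{lemma}

\begin{proof}
We begin with Day's convexity argument. Let $\mathcal P$ be the convex set of
finitely supported $f:G\to\cZ_+$ with $\sum_gf(g)=1$, and put
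$\Theta_f(F):=\sum_gf(g)F(g)$. For self-adjoint $F\in\cL$ and
$0\le\chi\in L^1(\mu)$,
\[
\int\chi\,\Theta(F)\,d\mu\le\int\chi\,\sup_gF(g)\,d\mu
=\sup_{f\in\mathcal P}\int\chi\,\Theta_f(F)\,d\mu .
\]
On $\cZ$-linear maps $T$, any real functional $\sum_j\int\chi_jT(F_j)\,d\mu$ can
be written as $\int\chi\,T(F)\,d\mu$ with $\chi=\sum_j|\chi_j|$. So by the
Hahn--Banach theorem there is a net with $\Theta_{f_i}\to\Theta$ pointwise
weak$^*$. By equivariance, $\Theta_{sf_i}\to\Theta$ for each $s$ as well.

Let $\bar f(g):=\sum_hz_{hg^{-1}}f(h)$. At $y$ this is the mass that $f$ gives
to the coset $H_yg$, and $\overline{sf}=s\bar f$. We have just shown that
$\bar f_i-s\bar f_i\to0$ weakly in $L^1(\mathcal G)$. Taking convex
combinations, we may assume that the convergence is in norm for every $s$.

For $f\in\mathcal P$ put $c_g:=f(g)\bar f(g)^{-1/2}\in\cZ$, with $0/0=0$, and
define
\[
\Psi_f(b):=\sum_{g,h}c_gU_g\,\Phi(\delta_g^*b\delta_h)\,U_h^*c_h .
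\]
This map is completely positive and vanishes on $I$. By \eqref{eq-field},
\[
\Psi_f(a\delta_s)=\rho(a)k_f(s)U_s,\qquad
k_f(s):=\sum_{g,h}c_g\,z_{shg^{-1}}\,U_sc_hU_s^* .
\]
The value of $k_f(s)$ at $y$ is the inner product of the unit vectors
$\bar f^{1/2}$ and $(s\bar f)^{1/2}$ in $\ell^2(H_y\backslash G)$. Thus
$k_f(e)=1$, so $\Psi_f$ is contractive. Moreover $0\le k_f(s)\le1$ and
\[
\int(1-k_f(s))\,d\mu\le\|\bar f-s\bar f\|_1 .
\]
Hence $\Psi_{f_i}(b)\to(\rho\rtimes U)(b)$ strongly for every $b\in B$.
\end{proof}

\subsection{The Inner Part of a Covariant Representation}

For the rest of the section, $\rho\rtimes U$ is an irreducible representation of
$B$ on $\cH$ with kernel $J$. We make no assumption on $\alpha$ or $J$ until
\S\ref{sub-hyp}. Put $M:=\rho(A)''$, and write $\alpha_g$ also for $\Ad U_g$ on
$M$. Let
\[
\mathcal I_g:=\{x\in M:xm=\alpha_g(m)x\text{ for all }m\in M\}.
\]
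By \cite{Kal}, $\mathcal I_g=Z(M)u_g$ for a partial isometry $u_g$ whose initial
and final projections are the same $\alpha_g$-invariant central projection
$z_g$. Furthermore, $\alpha_g$ is properly outer on $M(1-z_g)$. Put
$v_g:=u_g^*U_g$. Then
\[
v_g\in M'\qquad\text{and}\qquad z_gU_g=u_gv_g .
\]
We have $\mathcal I_g\mathcal I_h\subset\mathcal I_{gh}$,
$\mathcal I_g^*=\mathcal I_{g^{-1}}$ and
$\alpha_s(\mathcal I_g)=\mathcal I_{sgs^{-1}}$. It follows that $(z_g)$ is a
field of subgroups in $Z(M)$.

Let $V\subset M'$ be the von Neumann algebra generated by $Z(M)$ and the $v_g$.
Since $U_sv_gU_s^*\in Z(M)v_{sgs^{-1}}$, it is normalized by $U$. The $z_g$ also
form a field of subgroups in $Z(V)$, with the same map $\Phi$. Irreducibility
gives $Z(V)^G=\C$.

Now we separate $M$ from $V$. Let $\cH=\int_Y^\oplus\cH_y\,d\mu(y)$ be the
central decomposition of $M$. Then $M$ and $V$ decompose into factors $M_y$ and
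algebras $V_y\subset M_y'$. Put
\[
\cK:=\int_Y^\oplus\cH_y\otimes\cH_y\,d\mu(y),\qquad
N:=\int_Y^\oplus M_y\,\bar\otimes\,V_y\,d\mu(y).
\]
Write $x\boxtimes v$ for the field $x_y\otimes v_y$. We identify $M$ with
$M\boxtimes1$ and $V$ with $1\boxtimes V$. The two identifications agree on
$Z(M)$, and $Z(N)=Z(V)$.

Each $U_s$ is given by a nonsingular transformation of $Y$ and unitaries between
the fibres. The tensor squares of these unitaries implement an action $\beta$ of
$G$ on $N$ with
\[
\beta_s(x\boxtimes v)=U_sxU_s^*\boxtimes U_svU_s^*.
\]
The elements $w_g:=u_g\boxtimes v_g$ do not depend on the choice of $u_g$.
Changing $u_g$ by a central unitary changes $v_g$ by its inverse, and the two
cancel. Consequently, for $x\in N$,
\begin{equation}\label{eq-w}
\begin{gathered}
w_e=1,\qquad w_g^*=w_{g^{-1}},\qquad w_gw_h=z_gz_hw_{gh},\\
w_gx=\beta_g(x)w_g,\qquad\beta_s(w_g)=w_{sgs^{-1}}.
\end{gathered}
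\end{equation}

A measurable field $\eta$ of unit vectors defines an isometry $S_\eta:\cH\to\cK$
by $(S_\eta\xi)_y=\xi_y\otimes\eta_y$. The \emph{slices}
$x\mapsto S_{\eta'}^*xS_\eta$ are normal $M$-bimodule maps from $N$ to $M$, and
they separate the points of $N$.

\subsection{Inducing to a Factor Representation}

Over each $y$, the function $g\mapsto w_g$ is a unitary representation of $H_y$
extended by zero. So it is positive definite. Let $\cV$ be the Hausdorff
completion of $\C[G]\otimes\cK$ for the form
\[
\ip{g\otimes\zeta}{h\otimes\zeta'}:=\ip{w_{h^{-1}g}\zeta}{\zeta'}.
\]
By \eqref{eq-w}, the formulas
\[
W_s(g\otimes\zeta):=sg\otimes\zeta,\qquad
x(g\otimes\zeta):=g\otimes\beta_g^{-1}(x)\zeta
\]
define a unitary representation of $G$ and a faithful normal representation of
$N$, with $W_sxW_s^*=\beta_s(x)$. We regard $N$ as acting on $\cV$. Let
$\Lambda$ be the representation of $B$ on $\cV$ with
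$\Lambda(a\delta_g)=\rho(a)W_g$, and put $R:=\Lambda(B)''$.

The projection $p$ onto $e\otimes\cK$ commutes with $N$, and $pW_gp=w_gp$. The
partial isometry $W_gz_gp$ and its compression $w_gp$ have the same initial
projection, so they are equal. For $k=h^{-1}gh$ this gives
$W_gz_gW_hp=W_hw_kp=w_gW_hp$. Hence
\begin{equation}\label{eq-Wz}
W_gz_g=w_g .
\end{equation}
Therefore $R$ contains $M$ and all the $v_g$. So $R\supset N$, and $R$ is the
weakly closed span of the spaces $NW_g$.

The formula $pxp=\cE(x)p$ now defines a normal conditional expectation
$\cE:R\to N$ with $\cE(W_g)=w_g$. It satisfies
$\cE\circ\Ad W_s=\beta_s\circ\cE$. If $\cE(x^*x)=0$, it follows that $xW_sp=0$
for all $s$. Thus $\cE$ is faithful.

\begin{lemma}\label{lem-factor}
We have $N'\cap R=Z(V)$, and $R$ is a factor.
\end{lemma}

\begin{proof}
Let $x\in N'\cap R$, and put $x_0:=x-\cE(x)$, which also commutes with $N$. The
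element $T:=\cE(x_0W_g)$ satisfies $Tm=\alpha_g(m)T$ for $m\in M$. So all its
slices lie in $\mathcal I_g$, and $T=Tz_g$. By \eqref{eq-Wz},
$T=\cE(x_0)w_g=0$. Thus $\cE(x_0R)=0$, and $x_0=0$ by faithfulness. This shows
that $N'\cap R=Z(N)=Z(V)$. Finally, $Z(R)\subset Z(V)^G=\C$.
\end{proof}

For the next lemma we need a theorem of Connes \cite[Theorem~1.2.1]{Con75}. Let
$\sigma$ be a properly outer automorphism of a countably decomposable von
Neumann algebra, and let $\varepsilon>0$. Then every nonzero projection has a
nonzero subprojection $q$ with $\|q\sigma(q)\|\le\varepsilon$.

\begin{lemma}\label{lem-kill}
We have $\Lambda(J)=0$.
\end{lemma}

\begin{proof}
Fix a field $\eta$ of unit vectors. Let $E:M'\to Z(M)$ be the conditional
expectation given by $E(v)(y)=\ip{v_y\eta_y}{\eta_y}$. Define
$m_\eta:B\to M$ by
\begin{equation}\label{eq-m}
m_\eta(b):=S_\eta^*\cE(\Lambda(b))S_\eta,\qquad\text{so that}\quad
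m_\eta(a\delta_g)=\rho(a)u_gE(v_g).
\end{equation}
We claim that $\|m_\eta(b)\|\le\|(\rho\rtimes U)(b)\|$ for self-adjoint $b$. We
may assume that $b=\sum_{g\in Q}a_g\delta_g$ with $Q$ finite. Put
$m:=m_\eta(b)$ and fix $\varepsilon>0$.

There is a nonzero spectral projection of $m$ all of whose nonzero
subprojections $q$ satisfy $\|qmq\|\ge\|m\|-\varepsilon$. Passing to
subprojections finitely many times, we can arrange that for each $g\in Q$ and
suitable scalars $c_g$,
\[
\|q\rho(a_g)u_gq-c_gq\|\le\varepsilon
\quad\text{and}\quad
\|q\rho(a_g)(1-z_g)U_gq\|\le\varepsilon .
\]
For the first inequality, take spectral projections of the compressed real and
imaginary parts. The second is trivial if $q\le z_g$. Otherwise replace $q$ by
$q(1-z_g)$, write $\rho(a_g)$ as a linear combination of unitaries $x\in M$, and
apply Connes' theorem to each $\Ad x\circ\alpha_g$ on $M(1-z_g)$. Both
inequalities persist when $q$ is made smaller.

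Put $v:=\sum_gc_gv_g\in M'$. Then
\[
\|q(\rho\rtimes U)(b)q-qv\|\le2|Q|\varepsilon
\quad\text{and}\quad
\|qmq-qE(v)\|\le|Q|\varepsilon .
\]
If $z$ is the central support of $q$, then
\[
\|qE(v)\|=\|E(zv)\|\le\|zv\|=\|qv\| .
\]
Hence $\|m\|\le\|(\rho\rtimes U)(b)\|+(3|Q|+1)\varepsilon$, which proves the
claim.

For $b\in J$, the claim shows that $m_\eta(b^*b)=0$ for all $\eta$. The ranges
of the $S_\eta$ span $\cK$, so $\cE(\Lambda(b^*b))=0$. Since $\cE$ is faithful,
$\Lambda(b)=0$.
\end{proof}

\subsection{Where Amenability and Nuclearity Enter}\label{sub-hyp}

We use the following standard facts. A representation of a nuclear
$C^*$-algebra generates an injective von Neumann algebra. If $V_0\subset
B(\cH_0)$ is injective, then multiplication $V_0'\odot V_0\to B(\cH_0)$ is
continuous for the minimal norm \cite[\S\S3.8, 9.3]{BO}. Almost every fibre of
an injective direct integral is injective \cite[Proposition~6.5]{Con76}.

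\begin{prop}\label{prop-kernel}
Under either hypothesis of Theorem~\ref{thm-set}, $\ker\Lambda=J$.
\end{prop}

\begin{proof}
We first show that almost every $V_y$ is injective, and that the field $(z_g)$
is coamenable in $Z(M)$ or in $Z(V)$.

Suppose that $\alpha$ is amenable. Then $Z(M)$ is an invariant direct summand of
$Z(A^{**})$, and the given expectation restricts to $\cL$. So the field is
coamenable in $Z(M)$. The group $H_y$ is unitarily implemented in the factor
representation $\rho_y$, so it is amenable by Lemma~\ref{lem-amen}. As $V_y$ is
generated by a projective representation of $H_y$, it is injective.

Suppose instead that $B/J$ is nuclear. By Lemma~\ref{lem-kill}, $R$ is
injective. Following $\cE$ by a slice in the first variable gives a conditional
expectation of $R$ onto $V$. So $V$ and almost all $V_y$ are injective. Now form
$\cL$ with $\cZ=Z(V)$. The projections $p_g:=W_gpW_g^*$ commute with $N$ and
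have supremum $1$. From $pW_{g^{-1}h}p=w_{g^{-1}h}p$ we get
$p_gp_hp_g=z_{hg^{-1}}p_g$. It follows that
\[
p_gp_h=z_{hg^{-1}}p_g=z_{hg^{-1}}p_h .
\]
Hence for each $F\in\cL$ there is a unique $\hat F\in B(\cV)$ with
$\hat Fp_g=F(g)p_g$ for all $g$. The map $F\mapsto\hat F$ is a homomorphism into
$N'$. It is the identity on $Z(V)$, and $W_s\hat FW_s^*=\widehat{sF}$. Let
$P:B(\cV)\to R$ be a conditional expectation. Then $\Theta(F):=P(\hat F)$ lies
in $N'\cap R=Z(V)$ by Lemma~\ref{lem-factor}. It is equivariant because
$W_s\in R$. So the field is coamenable in $Z(V)$.

In both cases, multiplication $M_y\otimes_{\min}V_y\to B(\cH_y)$ is a
contraction for almost every $y$. It sends the fibre of
$\cE(\Lambda(a\delta_g))=\rho(a)u_g\boxtimes v_g$ to the fibre of
$\Phi(a\delta_g)=\rho(a)u_gv_g$. Therefore
\[
\|\Phi(b)\|\le\|\cE(\Lambda(b))\|
\]
for finite sums $b$, and so for all $b\in B$. Thus $\Phi(\ker\Lambda)=0$, and
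Lemma~\ref{lem-reiter} gives $\ker\Lambda\subset J$. The reverse inclusion is
Lemma~\ref{lem-kill}.
\end{proof}

\subsection{Selecting a Pure State}

The last step is a variant of Effros's observation \cite{Eff} that almost all
components of a homogeneous representation have the same kernel.

\begin{proof}[Proof of Theorem~\ref{thm-set}]
Since $\Prim(B/J)$ is second countable, there are ideals $I_n\supsetneq J$ such
that every ideal properly containing $J$ contains some $I_n$. Consider the
following condition on a state $\psi$ of $B$:
\begin{equation}\label{eq-generic}
\psi(J)=0\qquad\text{and}\qquad\|\psi|_{I_n}\|=1\quad\text{for all }n .
\end{equation}
It implies that the GNS representation of $\psi$ has kernel $J$. If $\psi$
satisfies \eqref{eq-generic} and is an average of states, then almost all of
these states satisfy it too. This follows by monotone convergence along
countable approximate identities of $J$ and of the $I_n$.

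By Lemma~\ref{lem-factor} and Proposition~\ref{prop-kernel}, $\Lambda$ is a
factor representation with kernel $J$. So it is nondegenerate on each $I_n$, and
all its vector states satisfy \eqref{eq-generic}. One such state is
$\psi=\ip{m_\eta(\cdot)\xi}{\xi}$, where $m_\eta$ is as in \eqref{eq-m} and
$\xi\in\cH$ is a unit vector.

Decompose $\cH$ with respect to a maximal abelian subalgebra of $M'$. Then
$\rho$ becomes a direct integral of irreducible representations $\pi_t$. The map
$m_\eta$ takes values in $M$ and extends $\rho$. Since $B$ is separable,
$m_\eta$ decomposes into completely positive contractions extending the
$\pi_t$. Thus $\psi$ is an average of states that are pure on $A$, and one of
them satisfies \eqref{eq-generic}.

By Lemma~\ref{lem-mackey}(b), that state has the form $\theta\circ E_\phi$. By
Choquet's theorem, $\theta$ is an average of pure states of $C_\phi$. So we may
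take $\theta$ to be pure, and then $J=\ker\Ind(\phi,\tau_\theta)$.
\end{proof}

\section{The topology}\label{sec-top}

In this section $\alpha$ is amenable. The main point is the following.

\begin{prop}\label{prop-closed}
Let $\Sigma\subset X$ be closed and $\Gamma$-invariant, and put
$I:=\bigcap_{x\in\Sigma}\Ind(x)$. If $\Ind(\phi,L)\supset I$, then
$(\phi,L)\in\Sigma$.
\end{prop}

Fix $\Sigma$ and $\phi$. Put
\[
\Sigma_\phi:=\{L':(\phi,L')\in\Sigma\},\qquad
K:=\bigcap_{L'\in\Sigma_\phi}L',
\]
with $K=C_\phi$ if $\Sigma_\phi$ is empty. A pure state of $C_\phi$ vanishing on
$K$ is a limit of pure states associated with members of $\Sigma_\phi$
\cite[\S3.4]{Dix}. So Definition~\ref{def-top}, with $\phi_n=\phi$, shows that
$\Sigma_\phi$ is the set of all primitive ideals containing $K$.

Call a set $\cS$ of states of $B$ \emph{admissible} if $\theta(K)=0$ whenever
$\theta\circ E_\phi$ lies in the weak$^*$ closure of $\cS$. Then
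\begin{equation}\label{eq-hull}
\text{the convex hull of an admissible set is admissible.}
\end{equation}
Indeed, a state $\theta\circ E_\phi$ in the closed convex hull is the barycenter
of a probability measure on the compact set $\overline{\cS}$. Since $\phi$ is
pure, this measure is carried by the extensions of $\phi$. Now apply
Lemma~\ref{lem-mackey}(b).

Let $(\phi',L')\in\Sigma$, let $\tau'$ be an irreducible representation with
kernel $L'$, and let $\zeta\in\cH_{\phi'}\otimes\cH_{\tau'}$ be a unit vector.
The corresponding vector state of $\Ind(\phi',\tau')$ is
\[
\psi_\zeta(a\delta_g)=
\ip{(\pi_{\phi'}(a)u_{\phi'}(g)\otimes\tau'(t_g))\zeta}{\zeta}
\quad\text{for }g\in G_{\phi'},
\]
and it vanishes on $A\delta_g$ for other $g$. Let $\cS_1$ be the set of all
these states, and let $\cS_0$ consist of those for which $\zeta$ is an
elementary tensor. By Kadison transitivity and the invariance of $\Sigma$, every
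member of $\cS_0$ is a state of the kind appearing in Definition~\ref{def-top}.
Hence $\cS_0$ is admissible. We enlarge this set in two steps. Fix a free
ultrafilter $\cU$ on the natural numbers.

\begin{lemma}\label{lem-entangled}
The set $\cS_1$ is admissible.
\end{lemma}

\begin{proof}
Suppose that $\psi_{\zeta_n}\to\theta\circ E_\phi$, where
$\zeta_n\in\cH_{\phi_n}\otimes\cH_{\tau_n}$. Let $H$ be the group of those
$g\in G_\phi$ that lie in $G_{\phi_n}$ for $\cU$-almost all $n$. It is amenable
by Lemma~\ref{lem-amen}.

The ultraproduct of the spaces $\cH_{\phi_n}\otimes\cH_{\tau_n}$ carries a
representation of $A$ and two commuting projective representations of $H$,
namely $(u_{\phi_n}(g)\otimes1)_n$ and $(1\otimes\tau_n(t_g))_n$. The first
implements $\alpha$, and the second commutes with $A$. On the
$\pi_\phi$-isotypic subspace $\cH_\phi\otimes\cK$ they therefore have the form
$u_\phi(g)\otimes\sigma(g)$ and $1\otimes\tau(g)$. Here $\sigma$ and $\tau$ are
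commuting projective representations, and the product of their cocycles is
$\bar\omega_\phi$. So
\[
\sigma\cdot\tau:t_g\mapsto\sigma(g)\tau(g)
\quad\text{and}\quad
\sigma\otimes\tau:t_g\mapsto\sigma(g)\otimes\tau(g)
\]
are representations of $C^*(H,\bar\omega_\phi)$. Let
$r:C_\phi\to C^*(H,\bar\omega_\phi)$ be the canonical expectation. Since
$(\zeta_n)_n=\xi_\phi\otimes\zeta$ for some $\zeta\in\cK$, we have
\begin{equation}\label{eq-theta}
\theta=\ip{(\sigma\cdot\tau)(r(\cdot))\zeta}{\zeta}.
\end{equation}

Take unit vectors $\eta,\eta'\in\cK$. Represent $\xi_\phi\otimes\eta$ and
$\xi_\phi\otimes\eta'$ by sequences of unit vectors $\eta_n$ and $\eta_n'$. For
$g\in G_{\phi_n}$ put
\[
\psi_n(a\delta_g):=
\ip{(\pi_{\phi_n}(a)u_{\phi_n}(g)\otimes1)\eta_n}{\eta_n}\,
\ip{(1\otimes\tau_n(t_g))\eta_n'}{\eta_n'},
\]
and put $\psi_n(a\delta_g):=0$ otherwise. This state comes from a product of
normal states of $B(\cH_{\phi_n})$ and $B(\cH_{\tau_n})$, so it is a countable
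convex combination of members of $\cS_0$. The limit of $\psi_n$ along $\cU$
extends $\phi$. Evaluating it on $A\delta_g$ for $g\in G_\phi$, we see that it
is $\theta'\circ E_\phi$, where
\[
\theta'=\ip{(\sigma\otimes\tau)(r(\cdot))\,\eta\otimes\eta'}{\eta\otimes\eta'}.
\]
By \eqref{eq-hull}, $\theta'(K)=0$.

Now $r(K)$ is a self-adjoint algebraic ideal of $C^*(H,\bar\omega_\phi)$, and
elementary tensors span $\cK\otimes\cK$. Hence $(\sigma\otimes\tau)(r(K))=0$.
The algebra generated by $\sigma(H)$ is nuclear, so $\sigma\cdot\tau$ is weakly
contained in $\sigma\otimes\tau$. By \eqref{eq-theta}, $\theta(K)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-closed}]
Let $\theta$ be a state of $C_\phi$ vanishing on $L$. It suffices to show that
$\theta(K)=0$, for then $K\subset L$.

Let $\rho\rtimes U$ be the direct sum of infinitely many copies of irreducible
representations $\Ind(\phi',\tau')$, one for each point of $\Sigma$. Its kernel
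is $I$. As $\theta\circ E_\phi$ vanishes on $I$, it is the limit of the vector
states given by a sequence of unit vectors $\zeta_n$ \cite[\S3.4]{Dix}.

The space of $\rho$ is the direct sum of the translates of the subspaces
$\cH_{\phi'}\otimes\cH_{\tau'}$. The group $G$ permutes these summands, and the
stabilizer of each is its little group. Let $z_g$ be the projection onto the sum
of the summands fixed by $g$. These projections commute with each other and with
$\rho(A)$, and they satisfy \eqref{eq-field} in the algebra they generate. Since
$\Sigma$ is invariant, for every unit vector $\chi$ the state
\begin{equation}\label{eq-cut}
a\delta_g\mapsto\ip{\rho(a)z_gU_g\chi}{\chi}
\end{equation}
is a countable convex combination of members of $\cS_1$.

Pass to the ultrapower of $(\rho,U)$ along $\cU$, and let $\cH_\phi\otimes\cK$
be its $\pi_\phi$-isotypic subspace. For $g\in G_\phi$, the operators $U_g$ and
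$z_g$ act there as $u_\phi(g)\otimes\tau(t_g)$ and $1\otimes z_g'$. By
Lemma~\ref{lem-mackey}(a), $(\zeta_n)_n=\xi_\phi\otimes\zeta$ and
$\theta=\ip{\tau(\cdot)\zeta}{\zeta}$.

Given a unit vector $\eta\in\cK$, apply \eqref{eq-cut} to a sequence of unit
vectors representing $\xi_\phi\otimes\eta$, and take the limit along $\cU$. The
limit is $\theta_\eta\circ E_\phi$, where
\[
\theta_\eta(t_g)=\ip{z_g'\tau(t_g)\eta}{\eta}.
\]
By Lemma~\ref{lem-entangled} and \eqref{eq-hull}, $\theta_\eta(K)=0$. So the
completely positive map $t_g\mapsto z_g'\tau(t_g)$ vanishes on $K$.

Let $\tilde G$ be the group generated by the $t_g$. It is a countable central
extension of $G_\phi$, so it is amenable, and $C_\phi$ is a quotient of
$C^*(\tilde G)$. Restrict to the separable subspace generated by $\zeta$ under
$\tau(\tilde G)$ and the $z_g'$. There the $z_g'$, pulled back to $\tilde G$,
form a field of subgroups in the von Neumann algebra they generate. Apply
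Lemma~\ref{lem-reiter} with coefficient algebra $\C$, group $\tilde G$, and the
preimage of $K$ in $C^*(\tilde G)$. We obtain $\tau(K)\zeta=0$, so
$\theta(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-top}]
Surjectivity is Theorem~\ref{thm-set}. For an ideal $I$,
Lemma~\ref{lem-mackey}(c) gives
\[
\Sigma_I:=\{x\in X:\Ind(x)\supset I\}=\{(\phi,L):E_\phi(I)\subset L\}.
\]
If the points $(\phi_n,L_n)$ in Definition~\ref{def-top} belong to $\Sigma_I$,
then $\theta\circ E_\phi$ vanishes on $I$. Hence so does its GNS representation,
and $E_\phi(I)\subset\ker\tau_\theta$. Thus $\Sigma_I$ is closed, and $\Ind$ is
continuous.

By Proposition~\ref{prop-closed}, every closed invariant set has the form
$\Sigma_I$. By surjectivity, $\Sigma_I$ determines $I$. This gives the stated
bijection.

If $O\subset X$ is open, then the complement of $\Gamma O$ is some $\Sigma_I$.
So $\Ind(O)=\Ind(\Gamma O)=\{J:J\not\supset I\}$ is open. Finally, the closure
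of $\Gamma x$ is the smallest closed invariant set containing $x$, which is
$\Sigma_{\Ind(x)}$. So two points have the same image exactly when their orbits
have the same closure.
\end{proof}

\section{Regular inclusions and examples}\label{sec-reg}

We now deduce the remaining results of the introduction. The passage from a
grading to an action is the usual form of Takai duality for Fell bundles; see
\cite{Aba}.

\begin{proof}[Proof of Theorem~\ref{thm-reg}]
In case (b) we first produce a grading. Choose normalizers $n_1,n_2,\dots$ that
generate $D$, and let $X_i$ be the closed span of $An_iA$. Then $n_i\in X_i$,
and $X_iX_i^*$ and $X_i^*X_i$ lie in $A$. Let $G$ be the free group on
$s_1,s_2,\dots$. Put $D_e:=A$. For a nontrivial reduced word $g$, let $D_g$ be
the closed span of the product obtained by replacing $s_i$ with $X_i$ and
$s_i^{-1}$ with $X_i^*$. Each cancellation produces a factor in $A$, which is
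absorbed by its neighbors. So the $D_g$ grade $D$.

In both cases, let $\mathbb K$ be the compact operators on $\ell^2(G)$, with
matrix units $e_{g,h}$. Put
\[
A_1:=\overline{\operatorname{span}}\{d\otimes e_{g,h}:d\in D_{g^{-1}h}\}
\subset D\otimes\mathbb K .
\]
This is a nondegenerate $C^*$-subalgebra, and it is normalized by
$1\otimes\lambda$, where $\lambda$ is the left regular representation. The
resulting homomorphism $A_1\rtimes G\to D\otimes\mathbb K$ is onto, since its
range contains $d\otimes e_{g,h}$ for all $d\in D_k$ and all $g,h,k$.

Let $J\in\Prim(D)$, and apply Theorem~\ref{thm-set} to the preimage of
$J\otimes\mathbb K$. We get an irreducible representation
$\sigma\otimes\mathrm{id}$ of $D\otimes\mathbb K$, with $\ker\sigma=J$, whose
restriction to $A_1$ is a direct sum of irreducibles. The projection
$1\otimes e_{e,e}$ is a multiplier of $A_1$, and the corresponding corner is
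$A$. Compressing an irreducible representation to a corner gives zero or an
irreducible representation. So $\sigma|_A$ is a direct sum of irreducibles. A
unit vector in one summand gives the required pure state.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-groups}]
The algebra $C^*(G)$ is graded by the countable group $G/N$, with $C^*(N)$ in
degree $e$. By Theorem~\ref{thm-reg}, the given representation is weakly
equivalent to an irreducible one whose restriction to $N$ is a direct sum of
irreducibles. The group $G$ permutes the isotypic subspaces transitively. As in
Lemma~\ref{lem-mackey}, the representation is then induced from the stabilizer
of one of them, where it is the tensor product of a projective extension of some
$\pi\in\hat N$ and an irreducible projective representation trivial on $N$.
\end{proof}

We close with two examples that mark the limits of Theorem~\ref{thm-set}. The
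first shows that hypotheses (a) and (b) cannot both be omitted.

\begin{example}
Let $G=\mathrm{SL}_2(\Z)$ act on $\T^2$, and let $\sigma$ be the natural
representation of $C(\T^2)\rtimes G$ on $L^2(\T^2)$. It is irreducible by
ergodicity. On the orthogonal complement of the constants, $G$ acts as on
$\ell^2(\Z^2\setminus\{0\})$. The stabilizers there are amenable and $G$ is not,
so there are no almost invariant vectors. Hence the range of $\sigma$ contains
the projection onto the constants, and with it all compact operators. Every
irreducible representation with the same kernel is therefore equivalent to
$\sigma$. But the restriction of $\sigma$ to $C(\T^2)$ has no irreducible
subrepresentation.
\end{example}

The second shows that discreteness is needed, even if we allow arbitrary closed
subgroups in place of little groups.

\begin{example}\label{ex-compact}
Let $A$ be an irrational rotation algebra with generators $u$ and $v$. Let
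$G=\T^2\rtimes\Z/4\Z$ act by the gauge action and the automorphism
$u\mapsto v$, $v\mapsto u^*$. Since $A\rtimes\T^2\cong\mathbb K$, we have
$A\rtimes G\cong\mathbb K\otimes\C^4$. The characters of $\Z/4\Z$ permute the
four irreducible representations freely. Each of the four restricts on $A$ to
the GNS representation of the trace, which is of type~II$_1$.

Let $H\subset G$ be a closed subgroup, and let $\sigma$ be a representation of
$A\rtimes H$ whose restriction to $A$ is a multiple of an irreducible
representation. We claim that $\ker\Ind_H^G\sigma$ is not primitive. If it were,
$\Ind_H^G\sigma$ would be a multiple of one of the four irreducibles. Then $H$
must map onto $\Z/4\Z$, since otherwise $\Ind_H^G\sigma$ is invariant under a
nontrivial character. The Lie algebra of $H$ is thus invariant under a quarter
turn, so $H=G$ or $H$ is finite.

The case $H=G$ is excluded because $\sigma|_A$ is type~I. Suppose $H$ is finite.
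Its elements outside $\T^2$ act nontrivially on $K_1(A)$. The inner gauge
automorphisms are those implemented by the monomials $u^mv^n$, and they form a
torsion-free group. So $H$ acts by outer automorphisms, and $A\rtimes H$ is
simple \cite{Kis}. Then $\sigma$ is faithful, and hence so is $\Ind_H^G\sigma$.
But the zero ideal of $A\rtimes G$ is not primitive.
\end{example}

\end{document}
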